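\documentclass{scrartcl}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{tikz}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{assumption}{Assumption}

\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Path lattices and routing with constant congestion in planar digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\textbf{Abstract.} We show that if $k$ source-sink pairs in a planar digraph admit a fractional routing of value $\nu$, then $\Omega(\nu/\log^{13}(2+\nu))$ of the pairs can be connected by directed paths that use every vertex at most four times. The paths can be found in deterministic polynomial time, and the same result holds for edge capacities. This gives a polylogarithmic approximation with constant congestion for maximum disjoint paths in planar digraphs with arbitrary demands. Without planarity, or without congestion, the integrality gap is polynomial. The proof reduces the problem to an $s$-$t$-plane graph and uncrosses the paths in its left/right lattice.
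\end{abstract}

\section{Introduction and preliminaries}

Planarity helps in packing paths because it allows us to order them. Ford and Fulkerson~\cite{FF} computed a maximum flow in an $s$-$t$-plane network by saturating its paths from top to bottom, and Borradaile and Klein~\cite{BK} extended this approach to all planar digraphs. Matuschke and Peis~\cite{MP} identified the underlying structure: the paths of an $s$-$t$-plane graph form a submodular and consecutive lattice in the sense of Hoffman and Schwartz~\cite{HS}. Submodularity allows any family of paths to be uncrossed into a chain, and consecutivity makes the packing problem on a chain integral.

These results concern a single commodity. With many commodities we arrive at the \emph{maximum disjoint paths problem}, and integrality fails badly. Take $k$ pairwise crossing line segments in general position, put vertices at their ends and crossings, and ask for a path between the two ends of each segment. The fractional optimum is at least $k/2$, but no two pairs can be connected disjointly (cf.~\cite{GVY}). Much of the research on routing has therefore asked whether the gap becomes small once a constant \emph{congestion} is allowed, that is, once each vertex or edge may be used a constant number of times.

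For undirected graphs the answer is yes. Chekuri, Khanna and Shepherd~\cite{CKS04,CKS05} obtained polylogarithmic approximations in planar graphs. For edge capacities these were improved to a constant factor with congestion~4~\cite{CKS09} and then with congestion~2~\cite{SS}. Chuzhoy~\cite{Ch}, Chuzhoy and Li~\cite{CL}, and Chekuri and Ene~\cite{CE} obtained polylogarithmic approximations with constant congestion in all undirected graphs.

For general digraphs the answer is no. With congestion $c$, rounding gives an $n^{O(1/c)}$-approximation~\cite{KoS}, and Chuzhoy, Guruswami, Khanna and Talwar~\cite{CGKT} showed that the integrality gap is $n^{\Omega(1/c)}$. For planar digraphs, two earlier results come closest to the question. Chekuri, Ene and Pilipczuk~\cite{CEP} gave a polylogarithmic approximation with congestion~5 for \emph{symmetric} demands, where a pair has to be connected in both directions. This was extended to minor-free digraphs in~\cite{CSS}. That approach builds on directed treewidth and does not apply to ordinary demands, not even in acyclic graphs. For ordinary demands, Kawarabayashi and Sidiropoulos~\cite{KaS} showed that \emph{fractional} multiflows are within a factor $O(\log^2 n)$ of multicuts, and Chekuri and Jain~\cite{CJ} extended this to vertex weights. For integral routing of ordinary demands with constant congestion, we know of no earlier subpolynomial bound in planar digraphs.

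\paragraph{Our results} We show that the answer is yes for planar digraphs. A fractional routing of value $\nu$ can be rounded in deterministic polynomial time to an integral routing of $\Omega(\nu/\log^{13}(2+\nu))$ pairs with congestion~4 (Theorem~\ref{thm:main}). There is no restriction on the demands or on the position of the terminals. We thus obtain $O(\log^{13}k)$-approximations with congestion~4 for both vertex-disjoint and edge-disjoint paths. We also obtain an approximate min-max relation between multicuts and quarter-integral multiflows in planar digraphs.

The overall plan, which is to split the instance along sparse cuts until a grid-like structure appears, is that of~\cite{CKS05}. However, we cut the intersection graph of the flow paths instead of the network. This choice is suggested by the work of Fox and Pach~\cite{FP} on string graphs, and it makes directed cuts unnecessary. One step adapts the separator argument of Alon, Seymour and Thomas~\cite{AST}. The grid we find can move a path in one direction only. We use the lattice of~\cite{MP} to show that this is enough.

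\paragraph{Outline} The rest of this section introduces the packing problem (Subsection~\ref{sub:packing}), families of paths (Subsection~\ref{sub:families}) and the left/right relation (Subsection~\ref{sub:leftright}). In Section~\ref{sec:frames} we route families that pass through a suitable $s$-$t$-plane graph, which we call a frame. Section~\ref{sec:general} reduces the general case to this one by means of two lemmas, whose proofs are given in the appendix. Section~\ref{sec:consequences} treats edge capacities, profits and multicuts.

\subsection{Path packings}\label{sub:packing}

We are given a planar digraph $G=(V,E)$ and pairs of vertices $(a_1,b_1),\dots,(a_k,b_k)$. We call $a_i$ the \emph{source} and $b_i$ the \emph{sink} of pair $i$. Paths are simple. Let $\mathcal{L}$ be the set of directed paths that lead from the source of a pair to its sink, each labeled with that pair. A \emph{fractional routing} is a feasible solution of
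\[
(P)\qquad \max\Big\{\sum_{P\in\mathcal{L}}y(P)\ :\ y\in\mathbb{R}_+^{\mathcal{L}},\ \sum_{P\ni x}y(P)\le 1\ \ \forall x\in V\Big\}.
\]
Its value is at most $k$. An optimal solution can be computed in polynomial time from the usual edge formulation.

\begin{definition}[Routing]
A \emph{routing with congestion $c$} is a set of paths in $\mathcal{L}$ that belong to distinct pairs, such that every vertex lies on at most $c$ of them.
\end{definition}

\subsection{Families of paths}\label{sub:families}

Connectivity, components and adjacency always refer to the underlying undirected graph. Two subgraphs or vertex sets \emph{meet} if they share a vertex, and they are \emph{disjoint} otherwise.

A \emph{family} is a multiset $\cP$ of paths in $\mathcal{L}$. Copies of a path count as different \emph{members}. A multiset of walks has \emph{load} at most $q$ if every vertex lies on at most $q$ of them. For a vertex set or subgraph $X$, the \emph{weight} $w(X)$ is the number of members of $\cP$ that meet $X$.

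\begin{lemma}[Linkage lemma]\label{lem:linkage}
The union of $m$ directed walks of load at most $q$ contains at least $m/q$ disjoint directed paths, each leading from the first vertex of some walk to the last vertex of some walk. They can be found in polynomial time.
\end{lemma}
\begin{proof}
A vertex set that meets all the walks has at least $m/q$ elements. Apply Menger's theorem.
\end{proof}

The lemma gives no control over which first vertex is joined to which last vertex. Our task is to regain this control.

\subsection{The left/right relation}\label{sub:leftright}

A plane graph is \emph{$s$-$t$-plane} if $s$ and $t$ lie on its infinite face. View its $s$-$t$-paths as sets of darts, that is, of edges with a direction of traversal. The difference of two such paths $P$ and $Q$ is a circulation, and hence a unique linear combination of the clockwise boundaries of the bounded faces. We write $P\succeq Q$ if all coefficients are nonnegative.

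\begin{theorem}[Matuschke and Peis {\cite[Section 2]{MP}}]\label{thm:lattice}
The simple $s$-$t$-paths of an $s$-$t$-plane graph form a lattice under $\succeq$. The join $P\vee Q$ is the uppermost path and the meet $P\wedge Q$ is the lowermost path in the union of $P$ and $Q$. The lattice is submodular:
\[
(P\vee Q)\cup(P\wedge Q)\subseteq P\cup Q\qquad\text{and}\qquad(P\vee Q)\cap(P\wedge Q)\subseteq P\cap Q.
\]
It is also consecutive: $P\succeq Q\succeq R$ implies $P\cap R\subseteq Q$.
\end{theorem}

In particular, join and meet can be computed in polynomial time, and together they use no dart more often than $P$ and $Q$ do.

\section{Uncrossing and routing in an $s$-$t$-plane frame}\label{sec:frames}

Informally, a frame is a disc that many members of our family traverse from left to right, and that many disjoint directed paths traverse from top to bottom. Before and after this traversal, the members may go anywhere, including through the disc.

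\begin{definition}[Frame]
A \emph{frame} for a family $\cP$ consists of subpaths of $m$ distinct members, called \emph{middles}, and of $c$ disjoint directed paths in the union of $\cP$, called \emph{columns}, together with an embedding of the following graph. Take the union of the middles and columns, and add a cycle on four new vertices $s,u,t,v$. For each middle, add a \emph{first edge} from $s$ to its first vertex and a \emph{last edge} from its last vertex to $t$; parallel edges are allowed. Join $u$ to the first vertex of each column and $v$ to its last vertex. The embedding must be plane, with the cycle $s,u,t,v$ bounding the infinite face.
\end{definition}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[>=stealth,scale=0.9]
\draw[gray] (0,0) ellipse (4.2 and 1.9);
\foreach \y in {-0.75,-0.25,0.25,0.75}{
 \draw[dotted] (-4.2,0)--(-2.6,\y); \draw[->] (-2.6,\y)--(2.6,\y); \draw[dotted] (2.6,\y)--(4.2,0);}
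\foreach \x in {-1.2,0,1.2}{
 \draw[dotted] (0,1.9)--(\x,1.15); \draw[->] (\x,1.15)--(\x,-1.15); \draw[dotted] (\x,-1.15)--(0,-1.9);}
\draw[line width=2pt,->] (-2.6,0.75)--(0,0.75)--(0,-0.25)--(2.6,-0.25);
\node[left] at (-4.2,0) {$s$}; \node[right] at (4.2,0) {$t$};
\node[above] at (0,1.9) {$u$}; \node[below] at (0,-1.9) {$v$};
\end{tikzpicture}
\caption{A frame after uncrossing. A column leads from any row to any lower row.}
\label{fig:frame}
\end{figure}

\begin{assumption}
Throughout this section, $\cP$ has load at most $q$ and a frame for $\cP$ is given. It is drawn as in Figure~\ref{fig:frame}.
\end{assumption}

A \emph{row} is a directed $s$-$t$-path that uses only first edges, last edges and edges of middles. Its \emph{inner} vertices, those other than $s$ and $t$, form a directed path in $G$. By submodularity, the join and the meet of two rows are rows. A row divides the bounded faces into those \emph{above} it, on the side of $u$, and those \emph{below} it. For rows, $P\succeq Q$ means that every face below $Q$ is below $P$. The first edges are ordered from top to bottom, and so are the last edges.

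\begin{lemma}[Order lemma]\label{lem:order}
Let $P\succeq Q\succeq R$ be rows.
\begin{enumerate}
\item The first edge of $P$ is equal to or above that of $Q$. The same holds for the last edges.
\item Every inner vertex common to $P$ and $R$ lies on $Q$.
\item Every column contains a directed subpath, possibly a single vertex, from $P$ to $Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Otherwise the face directly below the first (or last) edge of $Q$ is below $Q$ and above $P$.

(2) Such a vertex is incident with a face above $P$ and with a face below $R$. These faces are on different sides of $Q$.

(3) The column meets $Q$, since $Q$ separates $u$ from $v$. A common vertex $x$ is incident with a face below $Q$, so it lies on or below $P$. As $u$ is above $P$, the part of the column up to $x$ meets $P$.
\end{proof}

By (1) and submodularity, the join of two rows starts with the higher of their first edges and ends with the higher of their last edges. The meet takes the lower ones.

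\begin{lemma}[Chain lemma]\label{lem:chain}
From any $m'$ middles we can compute rows $R_1\succeq\dots\succeq R_{m'}$ such that $R_i$ starts with the $i$-th highest of their first edges and ends with the $i$-th highest of their last edges. Every inner vertex lies on at most $q$ of these rows. If $j-i\ge q$, then $R_i$ and $R_j$ have no inner vertex in common.
\end{lemma}
\begin{proof}
Let $R_1,\dots,R_{m'}$ be the middles, each extended by its first and last edge. For all pairs $i<j$ in lexicographic order, replace $(R_i,R_j)$ by $(R_i\vee R_j,R_i\wedge R_j)$. Once index $i$ has been processed, $R_i$ is an upper bound for all later rows, and it remains one. So we end with a chain.

No edge is used more often than at the start. Hence each of the $m'$ first edges and last edges is used exactly once, and their order follows from part (1) of the order lemma. Counting entering edges gives the bound $q$ at each inner vertex. The last claim then follows from part (2).
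\end{proof}

We can route a pair through the frame if its source reaches the start of a high row and its sink can be reached from the end of a low row. Two members that intersect provide such an opportunity. The following proof looks for these opportunities at successively finer scales. If there are few of them at every scale, then many members are nearly disjoint to begin with.

\begin{theorem}\label{thm:frame}
Let $\lambda$ be a positive integer with $16\lambda\le m/q\le 2^{\lambda}$. In polynomial time we can find, within the union of $\cP$, a routing with congestion~$4$ for at least $\min\{c,\ m/(150\lambda q)\}$ of the pairs that occur in $\cP$.
\end{theorem}

\begin{proof}
We only consider the $m$ members that have a middle. The \emph{prefix} of a member is its subpath from the source to the first vertex of the middle. Its \emph{suffix} is the subpath from the last vertex of the middle to the sink. We maintain a set of surviving members, partitioned into a sequence of nonempty \emph{blocks}, with two properties.
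\begin{itemize}
\item[(a)] The first edges of an earlier block are above those of a later block. The same holds for the last edges.
\item[(b)] Members of different blocks have disjoint prefixes, and they have disjoint suffixes.
\end{itemize}
Initially all members form one block. Let $h$ be the largest integer with $2^h\le m/(16\lambda q)$, so that $0\le h\le\lambda$. We perform up to $h$ rounds.

\medskip\noindent\emph{A round.}
In a block of size $n'$, call the $\lceil n'/2\rceil$ highest first edges \emph{upper} and the others \emph{lower}. Do the same for the last edges. A member is \emph{high} if both its edges are upper and \emph{low} if both are lower. It is \emph{falling} if only its first edge is upper and \emph{rising} if only its last edge is upper. There are as many rising members as falling ones. In each block, choose a maximal matching between high and low members, where two members may be matched if their prefixes meet or their suffixes meet.

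We call each falling member, and each two matched members, an \emph{exchange}. With an exchange we associate one source-sink pair and two directed walks. The \emph{in-walk} leads from the source to the head of an upper first edge of the block. The \emph{out-walk} leads from the tail of a lower last edge of the block to the sink. For a falling member, we take its pair, its prefix and its suffix. For a high member $P$ matched with a low member $Q$, there are two cases.
\begin{itemize}
\item If the prefixes meet, we take the pair of $Q$. The in-walk follows the prefix of $Q$ to a common vertex and continues on the prefix of $P$. The out-walk is the suffix of $Q$.
\item Otherwise we take the pair of $P$. The in-walk is the prefix of $P$. The out-walk follows the suffix of $Q$ to a common vertex and continues on the suffix of $P$.
\end{itemize}
Different exchanges involve different members. So the in-walks have load at most $q$ and lead to distinct first edges. Likewise, the out-walks have load at most $q$ and come from distinct last edges.

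If there are at least $m/(4\lambda)$ exchanges in total, we stop. Otherwise we delete the falling, rising and matched members, of which there are fewer than $m/(2\lambda)$. We then split each block into its remaining high members and its remaining low members. This preserves (a). It preserves (b) because the matchings are maximal.

\medskip\noindent\emph{Case 1: We stop in some round.}
At that time there are at most $2^{h-1}\le m/(32\lambda q)$ blocks. Apply the chain lemma to the surviving middles. By (a), each block corresponds to an interval of row indices. This interval has an \emph{upper part}, whose rows use the upper edges of the block, followed by a \emph{lower part}. The first edge of an exchange determines an \emph{in-index} in the upper part of its block, and its last edge determines an \emph{out-index} in the lower part.

Discard every exchange whose in-index is among the first $q$ or the last $q$ indices of its upper part. This discards at most $m/(16\lambda)$ exchanges. Divide all indices into consecutive \emph{groups} of size $q$, the last one possibly smaller, and number the groups. Classify the remaining exchanges by the parity of the group of the in-index and the parity of the group of the out-index. Keep the largest of the four classes. It has at least $3m/(64\lambda)\ge m/(22\lambda)$ exchanges.

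We build an auxiliary digraph from the kept exchanges. Take a copy of the union of their out-walks and a separate copy of the union of their in-walks. Add a start node and an end node for each group. For each exchange, add three edges:
\begin{itemize}
\item from the start node of the group of its out-index to the beginning of its out-walk;
\item from its sink in the first copy to its source in the second copy;
\item from the end of its in-walk to the end node of the group of its in-index.
\end{itemize}
Each exchange now gives a walk from a start node to an end node, and these walks have load at most $q$. The linkage lemma yields at least $m/(22\lambda q)$ disjoint paths from start nodes to end nodes.

Each of these paths passes from the first copy to the second exactly once, say from $b_i$ to $a_i$. It therefore provides an \emph{in-path} from $a_i$ to the first inner vertex of a row $R_e$, and an \emph{out-path} from the last inner vertex of a row $R_f$ to $b_i$. Here $e$ is the in-index and $f$ is the out-index of some kept exchange, not necessarily the same one. By (b), the in-path stays within the prefixes of one block, and the out-path stays within the suffixes of the same block. So $e$ is in the upper part of that block and $f$ is in its lower part. In particular, $R_e\succeq R_f$.

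The indices $e$ of different paths lie in different groups of equal parity, so they differ by more than $q$. The same is true of the indices $f$. Each $e$ differs from each $f$ by more than $q$, because of the exchanges we discarded. By the chain lemma, no two of all these rows share an inner vertex.

Keep at most $c$ of the paths, as many as possible, and give each its own column. To route its pair, follow the in-path, then $R_e$, then the column to $R_f$, then $R_f$, and finally the out-path. This is possible by part (3) of the order lemma. The in-paths are pairwise disjoint, and so are the out-paths, the inner parts of the rows, and the columns. Shortening the walks to paths thus gives congestion at most~4. The pairs are distinct because the in-paths start at distinct vertices.

\medskip\noindent\emph{Case 2: All $h$ rounds are completed.}
At least $m/2$ members survive. There are at most $2^h$ blocks, each of size at most $\lceil m/2^h\rceil\le 32\lambda q$. The blocks of size at most $q$ contain at most $m/16$ members in total. Hence at least $7m/(512\lambda q)$ blocks have size greater than $q$. Select every second one of these, starting with the first. This selects at least $m/(150\lambda q)$ blocks.

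Apply the chain lemma to the surviving middles. In each selected block pick one member, and let $M$ be its middle, extended to a row. Let $R_i$ and $R_j$ be the first and the last row of the block, and put
\[
M':=(M\wedge R_i)\vee R_j .
\]
Then $R_i\succeq M'\succeq R_j$. The first edge of $M$ lies between those of $R_i$ and $R_j$, so $M'$ has the same first edge as $M$. Similarly, it has the same last edge.

Between any two of the rows $M'$ lie more than $q$ rows of the chain. By part (2) of the order lemma, a common inner vertex would be on all of these, which is impossible. Replace the middle of each picked member by the inner part of $M'$. Together with (b), this gives a routing of distinct pairs with congestion at most~3.
\end{proof}

\section{Routing in a general planar digraph}\label{sec:general}

A family need not have a large frame. We show that if it has none, it can be split into two disjoint subfamilies at small cost.

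\begin{definition}[Separation]
A \emph{separation} of $\cP$ is a partition $(\cA,\cS,\cB)$ of its members such that $\cA$ and $\cB$ are nonempty and no member of $\cA$ meets a member of $\cB$. It is \emph{$\varphi$-sparse} if $|\cS|\le\varphi\min\{|\cA|,|\cB|\}$.
\end{definition}

\begin{assumption}
For Lemmas~\ref{lem:rail} and~\ref{lem:zone}, let $\lambda$ be a positive integer and put
\[
\varphi:=\frac{1}{2\lambda},\qquad \alpha:=\frac{\varphi}{12},\qquad \beta:=\frac{\varphi^2}{216},\qquad \eps:=\frac{\beta^2}{2}.
\]
Let $\cP$ be a family of $N$ members and load at most $q$, where $N>K\lambda^{13}q$ for a sufficiently large absolute constant $K$. Let $G$ be the union of $\cP$, with a fixed plane embedding.
\end{assumption}

Note that $\eps=\Theta(\lambda^{-4})$. We call a directed path in $G$ a \emph{rail} if its weight exceeds $\eps N$, and \emph{light} otherwise.

The first step produces many disjoint rails. If they do not exist, then the linkage lemma allows us to replace any large bundle of subpaths by a single light path. We can then cut the graph along light paths while destroying only few members, and planarity leads to a sparse separation.

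\begin{lemma}[Rail lemma]\label{lem:rail}
In polynomial time we can find a $\varphi$-sparse separation of $\cP$ or at least $\beta N/(2q)$ disjoint rails.
\end{lemma}

The second step turns the rails into a frame. We find two rails between which many members run, and divide the annulus between them into zones by disjoint paths. Either many members travel sideways across these paths, or many members stay inside a zone that is crossed by many rails. Both situations give a frame.

\begin{lemma}[Zone lemma]\label{lem:zone}
Given at least $\beta N/(2q)$ disjoint rails, we can find in polynomial time a frame for $\cP$ with $\Omega(\eps^3N)$ middles and $\Omega(\eps^3N/q)$ columns.
\end{lemma}

The constants hidden in this statement are absolute and do not depend on $K$. Both lemmas are proved in the appendix. We can now prove the main result.

\begin{theorem}\label{thm:main}
Given a fractional routing of value $\nu>0$ in a planar digraph, a routing of $\Omega(\nu/\log^{13}(2+\nu))$ pairs with congestion~$4$ can be found in deterministic polynomial time.
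\end{theorem}

\begin{proof}
If $\nu<1$, a single path suffices. Otherwise let $y$ be the fractional routing, and let $q$ be twice the number of paths in its support. Take $\lfloor q\,y(P)\rfloor$ copies of each path $P$. This gives a family of load at most $q$ whose size $N_0$ satisfies $q\nu/2\le N_0\le q\nu$. Put $\lambda:=\lceil\log_2(2+\nu)\rceil$.

We treat a family of $N$ members recursively, keeping $q$ and $\lambda$ fixed.
\begin{itemize}
\item If $N\le K\lambda^{13}q$, we route one pair along one of the members.
\item Otherwise we apply the rail lemma. If it returns a separation $(\cA,\cS,\cB)$, we delete $\cS$ and recurse on $\cA$ and on $\cB$.
\item If it returns rails, the zone lemma gives a frame with $m=\Omega(N/\lambda^{12})$ middles and $\Omega(N/(\lambda^{12}q))$ columns. We have $m/q\le\nu\le2^\lambda$, and $m/q\ge16\lambda$ because $K$ is large. We apply Theorem~\ref{thm:frame}.
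\end{itemize}
At each leaf of the recursion we route $\Omega(N/(\lambda^{13}q))$ pairs with congestion~4, within the union of the family at that leaf. These unions are pairwise disjoint. So different leaves route different pairs, and the total congestion is at most~4.

It remains to count the deleted members. Charge $\cS$ evenly to the smaller of $\cA$ and $\cB$. Each charged member pays at most $\varphi$, and the size of its family is at least halved. Only families with more than $q$ members are split, and $N_0\le2^\lambda q$. So a member is charged at most $\lambda$ times, and at most $\varphi\lambda N_0=N_0/2$ members are deleted. The leaves therefore contain at least $q\nu/4$ members, and we route $\Omega(\nu/\lambda^{13})$ pairs. The running time is polynomial since $N_0\le qk$.
\end{proof}

\section{Edge capacities, profits and multicuts}\label{sec:consequences}

Applied to an optimal solution of $(P)$, Theorem~\ref{thm:main} gives an $O(\log^{13}k)$-approximation with congestion~4 for maximum vertex-disjoint paths. In the edge version, the edges have positive integer capacities. A fractional routing must respect them and may send at most one unit for each pair.

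\begin{corollary}\label{cor:edge}
Given a fractional routing of value $\nu>0$ in a planar digraph with edge capacities, we can route $\Omega(\nu/\log^{13}(2+\nu))$ pairs in polynomial time so that the number of paths on each edge is at most four times its capacity.
\end{corollary}
\begin{proof}
Reduce capacities larger than $k$ to $k$, and replace each edge by parallel edges of capacity~1. Give each pair a new source and a new sink, attached to the old ones by edges of capacity~1. Subdivide every edge. Replace each original vertex of degree $d$ by a bidirected $d\times d$ grid, and attach its $d$ edges to the top row in their cyclic order. The resulting digraph is planar.

Send flow that enters a grid by edge $i$ and leaves it by edge $j$ down grid column $i$, along grid row $i$, and up grid column $j$. The vertex in grid row $i$ and grid column $j$ carries only flow that uses edge $i$ or edge $j$, so it carries at most two units. Halving the flow thus gives a feasible solution of $(P)$. Apply Theorem~\ref{thm:main}. Each subdivision vertex, and hence each edge of capacity~1, is used at most four times.
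\end{proof}

\begin{corollary}
If the pairs have nonnegative profits and the total profit of the routed pairs is to be maximized, both versions have an $O(\log^{14}k)$-approximation with congestion~$4$.
\end{corollary}
\begin{proof}
Remove the pairs whose sink cannot be reached from their source, and let $\pi$ be the largest remaining profit. The fractional optimum is at least $\pi$, so the pairs of profit below $\pi/(2k)$ contribute at most half of it. The others fall into $O(\log k)$ classes, in each of which the profits differ by a factor of at most~2. Round the fractional routing of the class that contributes most.
\end{proof}

Finally, a \emph{multicut} is a set of edges whose deletion destroys every directed path from a source to its sink. Kawarabayashi and Sidiropoulos~\cite{KaS} showed that in a planar digraph with $n$ vertices, the minimum multicut is at most $O(\log^2n)$ times the maximum fractional multiflow, where the flow of a pair is not bounded. This yields an approximate form of Menger's theorem for many commodities.

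\begin{corollary}
Let $G$ be a simple planar digraph with $n$ vertices, let $a_i\neq b_i$ for all $i$, and let $\tau$ be the minimum size of a multicut. Then there is a multiset of $\Omega(\tau/\log^{15}n)$ paths in $\mathcal{L}$ that uses every edge at most four times.
\end{corollary}
\begin{proof}
With unit capacities, the maximum fractional multiflow has value $\Omega(\tau/\log^2n)$, and its value is at most $|E|=O(n)$. Repeat each pair $|E|$ times and apply Corollary~\ref{cor:edge}.
\end{proof}

Conversely, such a multiset has at most $4\tau$ paths.

\section{Conclusion and outlook}

In planar digraphs, fractional and integral routing differ by at most a polylogarithmic factor once congestion~4 is allowed. The uncrossing that explains the uppermost path algorithm for one commodity is also what rounds the flow for many commodities, after a suitable $s$-$t$-plane part of the network has been found.

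Congestion~1 is ruled out by the example in the introduction. We do not know whether congestion 2 or~3 suffices. The obstacle in our proof is that prefixes and suffixes may pass through the frame. We have not optimized the exponent~13, and we do not know whether a constant factor is possible, as it is in undirected planar graphs with edge capacities. It is also natural to ask whether Theorem~\ref{thm:main} holds for digraphs that exclude a fixed minor, where no left/right order is available.

\appendix
\section*{Appendix}

\subsection*{Appendix to Section~\ref{sec:general}: The proof of the rail lemma}

\textbf{Lemma~\ref{lem:rail}.} \textit{In polynomial time we can find a $\varphi$-sparse separation of $\cP$ or at least $\beta N/(2q)$ disjoint rails.}

\begin{proof}
We describe a procedure that terminates as soon as it encounters one of the two objects. We use the relations $q\le\beta N$, $5\beta\le\alpha\le1/24$ and $9\beta=\varphi\alpha/2$.

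If $G$ is disconnected, there is a separation with $\cS=\emptyset$. Otherwise grow a connected vertex set $Z$, one vertex at a time, until $\alpha N\le w(Z)\le\alpha N+q$. Let $H:=G-Z$. For $X\subseteq V(H)$, let $\partial X$ be the set of members that contain an edge of $H$ with exactly one end in $X$. Call $X$ \emph{small} if it meets at most $N/4$ members, and \emph{large} if it contains at least $3N/4$ members entirely.

\medskip\noindent\emph{Step 1: Small and large sets.}
Suppose that $|\partial X|\le4\beta N$ and that $X$ is neither small nor large. Let $\cS$ consist of $\partial X$ and the members that meet $Z$. Then $|\cS|\le2\alpha N=\varphi N/6$. Every other member lies entirely inside or entirely outside $X$, and there are at least $N/4-2\alpha N\ge N/6$ members of each kind. This is a $\varphi$-sparse separation. So we may assume the following for every set $X$ that we construct:
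\begin{equation}\tag{$*$}
\text{if } |\partial X|\le4\beta N,\text{ then $X$ is small or large.}
\end{equation}

Contract $Z$ to one vertex and delete loops and parallel edges. Let $z_1,\dots,z_d$ be the neighbors of this vertex in the cyclic order of the embedding. In Steps 2 to 4 we fix $i$ with $0<i<d$ and put
\[
U:=\{z_1,\dots,z_i\},\qquad U':=\{z_{i+1},\dots,z_d\}.
\]
Our aim is to find a small set $X$ with $|\partial X|\le4\beta N$ that contains $U$ or contains $U'$.

\medskip\noindent\emph{Step 2: Connectors.}
A \emph{connector} is an undirected path in $H$ from $U$ to $U'$ of weight at most $\beta N$. We claim that deleting at most three connectors from $H$ leaves a large component. Every union $X$ of the remaining components has $|\partial X|\le3\beta N$, so $(*)$ applies to it. The empty union is small. The full union contains at least $N-2\alpha N$ members, so it is large. If we add the components one at a time, some component turns a small union into a large one. This component contains at least $N/2$ members, so it is large by $(*)$.

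We maintain a set of at most two disjoint connectors, initially empty. Let $C$ be the large component that remains after deleting them from $H$.

Suppose we find another connector inside $C$. We add it to the set. The new large component $C'$ meets $C$, so it is a proper subset of $C$. If we now have three connectors, then $C'$ is not adjacent to all of them. To see this, add to $H$ a vertex $z$ adjacent to $U$ and a vertex $z'$ adjacent to $U'$. This graph is planar, since it arises by splitting the contracted vertex along two intervals of its cyclic order. If $C'$ were adjacent to all three connectors, they would form a $K_{3,3}$ minor with $z$, $z'$ and $C'$. So we can drop a connector that is not adjacent to $C'$, and $C'$ remains a component.

Thus every new connector makes $C$ smaller, and at most $|V|$ of them are found.

\medskip\noindent\emph{Step 3: Searching for a connector in $C$.}
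In this step we only consider members that avoid the current connectors. The \emph{pieces} of such a member are the subpaths that remain when the vertices of $Z$ are deleted from it. A piece that meets $C$ lies in $C$.

We grow sets $B_0\subseteq B_1\subseteq\dots\subseteq C$, starting with $B_0:=U\cap C$. A member is \emph{active} in round $j$ if one of its pieces meets $B_j$ but is not contained in $B_j$. The search \emph{succeeds} if $B_j$ meets $U'$. Otherwise it \emph{stalls} if at most $2\beta N$ members are active. If it does neither, we construct $B_{j+1}$ as follows.

Start with $B':=B_j$. Call an active member \emph{completed} if all its pieces that meet $B_j$ are contained in $B'$. Suppose that more than $\beta N$ active members are not completed. Each of them has a subpath in $C$ with one end in $B_j$ and the other outside $B'$. At least half of these subpaths are directed away from $B_j$, or at least half are directed towards it. The linkage lemma, applied to that half, gives at least $\beta N/(2q)$ disjoint directed paths in $C$, each with one end in $B_j$ and the other outside $B'$. If all of them are rails, we are done. Otherwise we pick a light one and add to $B'$ its end outside $B'$. We repeat this until at most $\beta N$ active members are not completed, and put $B_{j+1}:=B'$.

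In this way, more than $\beta N$ members are completed in round $j$. Moreover, every vertex of $B_{j+1}\setminus B_j$ is joined to $B_j$ by a light path in $C$.

Suppose that a member is completed in two rounds $j<j'$. In round $j'$ it has a piece that meets $B_{j'}$ but is not contained in it. This piece does not meet $B_j$, since it would otherwise lie in $B_{j+1}$. The member was active in round $j$, so it has a second piece. It therefore meets $Z$, and each of its pieces contains a neighbor of $Z$. The piece under consideration lies in $C$ and avoids $B_0$, so it contains a vertex of $U'$. Hence $B_{j'+1}$ meets $U'$, and the search succeeds.

It follows that the search ends after at most $1/\beta+1\le2/\beta$ rounds. If it succeeds, then $U$ is joined to $U'$ within $C$ by at most $2/\beta$ light paths. Their union has weight at most $2\eps N/\beta=\beta N$, so it contains a connector, and we return to Step~2. Eventually the search must stall.

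\medskip\noindent\emph{Step 4: A stalled search.}
Let $B$ be the set at which the search stalls, and put
\[
X_1:=B\cup(V(H)\setminus C)\supseteq U,\qquad X_2:=V(H)\setminus B\supseteq U'.
\]
Every member of $\partial B$, $\partial X_1$ or $\partial X_2$ is active or meets one of the at most two connectors. So each of these three sets has size at most $4\beta N$, and $(*)$ applies. If $B$ is large, then $X_2$ is small. If $B$ is small, then $w(X_1)\le N/4+N/4$, because $C$ is large. In that case $X_1$ is not large, and hence it is small. This achieves the aim set in Step~1.

\medskip\noindent\emph{Step 5: The separation.}
Carry out Steps 2 to 4 for every $i$. Say that $i$ has type~1 if the set we obtain contains $U$, and type~2 otherwise. Using the empty set, we give type~1 to $i=0$ and type~2 to $i=d$. Note that $d\ge1$, since $G$ is connected and $w(Z)<N$. So there is an $i$ of type~1 such that $i+1$ has type~2. Let $X$ and $X'$ be the corresponding small sets, and put
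\[
Y:=Z\cup X\cup X'\cup\{z_{i+1}\}.
\]
Then $Y$ contains all neighbors of $Z$.

Let $\cA$ consist of the members contained in $Y$, let $\cB$ consist of those disjoint from $Y$, and let $\cS$ be the rest. An edge with exactly one end in $Y$ is an edge of $H$. So every member of $\cS$ belongs to $\partial X\cup\partial X'$ or contains $z_{i+1}$, and
\[
|\cS|\le8\beta N+q\le9\beta N=\varphi\alpha N/2.
\]
Furthermore, $|\cA|\ge w(Z)-|\cS|\ge\alpha N/2$ and $|\cB|\ge N-w(Z)-N/2-q\ge\alpha N/2$. So the separation is $\varphi$-sparse. All steps take polynomial time.
\end{proof}

\subsection*{Appendix to Section~\ref{sec:general}: The proof of the zone lemma}

\textbf{Lemma~\ref{lem:zone}.} \textit{Given at least $\beta N/(2q)$ disjoint rails, we can find in polynomial time a frame for $\cP$ with $\Omega(\eps^3N)$ middles and $\Omega(\eps^3N/q)$ columns.}

\begin{proof}
Let $r\ge\beta N/(2q)$ be the number of rails. Since $\eps^2\le\beta/2$, we have $\eps r\ge\eps^3N/q$. By the choice of $K$, we may assume that $\eps^3N/q$ exceeds any given constant.

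\medskip\noindent\emph{Step 1: Two rails with many members between them.}
Let $d(P)$ be the number of rails met by the member $P$. These numbers sum to at least $\eps Nr$. So the members with $d(P)\ge\eps r/2$ contribute at least $\eps Nr/2$ to the sum.

Consider such a member $P$, and let $d:=d(P)$. Number the rails it meets in the order of their first visits, and let $W'$ be any rail with a number greater than $d/2$. Walk backwards along $P$ from its first visit to $W'$, and list the earlier rails in the order in which they first appear. Let $W$ be any rail at a position greater than $d/4$ in this list. Then $P$ has a subpath from $W$ to $W'$ whose interior avoids $W$ and $W'$ and meets at least
\[
\lfloor d/4\rfloor\ge d/5\ge d_0:=\eps r/10
\]
other rails. There are at least $d/2$ choices for $W'$, and for each of them at least $\lfloor d/2\rfloor-\lfloor d/4\rfloor\ge d/5$ choices for $W$. So $P$ yields at least $d^2/10\ge d\,\eps r/20$ ordered pairs $(W,W')$.

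Summing over these members gives at least $\eps^2Nr^2/40$ pairs, counted with multiplicity. Hence some pair $(W,W')$ arises from $M\ge\eps^2N/40$ members. Fix one subpath as above in each of them, and call these subpaths \emph{strands}.

\medskip\noindent\emph{Step 2: Zones.}
Contract $W$ to a vertex $x$ and $W'$ to a vertex $x'$, and view the embedding on the sphere. Give each strand its own parallel copy of its first edge. The strands are then cyclically ordered around $x$. Put
\[
p:=\lceil40/\eps\rceil,\qquad \ell:=\lfloor M/(4pq)\rfloor=\Omega(\eps^3N/q).
\]
We may assume that $\ell\ge2$. Keep $4p\ell q$ strands and divide them, in their cyclic order, into $4p\ell$ consecutive groups of size $q$.

In each strand, delete $x'$ and replace $x$ by a node that represents its group. The resulting paths have load at most $q$. By the linkage lemma, their union contains $4p\ell$ disjoint paths, one from each group node. We thus obtain internally disjoint directed $x$-$x'$-paths $L_1,\dots,L_{4p\ell}$, each with nonempty interior, such that $L_g$ starts with the first edge of a strand of group $g$. They leave $x$ in this cyclic order. For $g<g'$, let $[g,g']$ be the closed disc that is bounded by $L_g$ and $L_{g'}$ and is swept out as we turn around $x$ from $L_g$ to $L_{g'}$ in this order.

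The \emph{zones} are the $p$ discs $[g,g+3\ell]$ with $g\equiv1\pmod{4\ell}$. Any two zones have only $x$ and $x'$ in common. The \emph{walls} of the zone $[g,g+3\ell]$ are the interiors of $L_g$ and $L_{g+3\ell}$. Its \emph{central} strands are the $(\ell-1)q$ strands of the groups $g+\ell+1,\dots,g+2\ell-1$. Their first edges lie in $[g+\ell,g+2\ell]$.

We say that a directed path \emph{crosses} $[g,g']$ if it has a subpath from the interior of one bounding path to the interior of the other that otherwise lies in the open disc. We call such a subpath a \emph{crossing}. Contracting the interior of each bounding path to a single vertex turns the boundary of the disc into a cycle on four vertices, two of which are $x$ and $x'$. This will be the outer cycle of our frame.

\medskip\noindent\emph{Case 1: In some zone, at least half of the central strands meet a wall.}
Follow such a strand until it first meets a wall. Up to that point it stays in the zone. So it crosses $[g,g+\ell]$ towards $L_g$, or it crosses $[g+2\ell,g+3\ell]$ towards $L_{g+3\ell}$. One of these two discs is therefore crossed in the same direction by at least $(\ell-1)q/4$ strands.

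In that disc, let the columns be the interiors of the $\ell-1$ paths $L_j$ that lie strictly between the bounding paths. Let the middles be the interiors of the crossings, one for each of these strands. They are nonempty, since they meet the columns. Put $u:=x$ and $v:=x'$, and let $s$ and $t$ be the contracted bounding paths. After adding parallel edges where necessary, this is a frame with $\Omega(\eps^3N)$ middles and $\Omega(\eps^3N/q)$ columns.

\medskip\noindent\emph{Case 2: In every zone, at least half of the central strands avoid the walls.}
The interiors of these strands lie in the open zone. So each zone is met by at least $d_0$ rails other than $W$ and $W'$.

We claim that any such rail meets at most two zones without crossing them. Consider three zones that it meets, and take a minimal subpath that meets all three. This subpath starts in one of the zones, ends in another, and has no further vertex in these two. It avoids $x$ and $x'$. So it enters the third zone by the wall facing the zone where it starts, and finally leaves by the wall facing the zone where it ends. Hence it crosses the third zone, which proves the claim.

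Since $pd_0\ge4r$, the number of pairs of a zone and a rail that crosses it is at least $pd_0-2r\ge pd_0/2$. Thus some zone is crossed by at least $d_0/2$ rails, and at least $d_0/4$ of them cross it in the same direction.

In that zone, let the columns be the interiors of these crossings, one for each rail. They are disjoint, and they are nonempty since they meet $L_{g+\ell}$. Let the middles be the interiors of the central strands that avoid the walls. Put $s:=x$ and $t:=x'$, and let $u$ and $v$ be the contracted walls. After adding parallel edges where necessary, this is a frame with at least $(\ell-1)q/2=\Omega(\eps^3N)$ middles and at least $d_0/4=\eps r/40=\Omega(\eps^3N/q)$ columns.

In both cases, all objects can be found in polynomial time.
\end{proof}

\end{document}
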